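# On blossoms, optimal transport and matchings in random maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the problem of pairing marked vertices of a map by paths of least total length, when the edge lengths are independent exponential variables. We show that the generating function of the expected optimal cost is one eighth of a squared Wasserstein distance. This "transport formula" holds for the Feynman graphs of any Gaussian integral, hence for maps of any genus with controlled vertex degrees. It follows from a decomposition into blossoms, whose recursive equation is the Monge–Ampère equation. For planar maps it reduces to a single integral, built from the generating functions of slices. We deduce, for every $k$, the exact expected cost of the minimum perfect matching of $2k$ random points on the Brownian sphere. This cost is asymptotic to $\beta k^{3/4}$, with $\beta=2^{9/4}\Gamma(3/10)/(\sqrt{15\pi}\,\Gamma(4/5))$.

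## 1. Introduction

### 1.1. General introduction

One of the main purposes of map enumeration is to obtain exact information on the geometry of random surfaces. Trees and slices give the law of the distance between two points [1,2] and of the distances between three points [3]. Ambjørn and Budd [4] obtained the analogous results for cubic maps with exponential edge lengths. Bouttier and Guitter [5] showed that slices also handle a condition bearing on all cycles at once, namely a lower bound on their length.

Here we solve a problem which involves arbitrarily many points. Given an even set $T$ of vertices, we pair them by paths of least total length. The edges used form a *minimum $T$-join*. A $T$-join is minimum exactly when, after the signs of the lengths of its edges are reversed, no cycle has negative length. We are thus dealing with a girth constraint for signed lengths. The problem contains the shortest path problem, the metric perfect matching and Chinese postman problems [6] and, by planar duality, the maximum cut problem [7].

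Random matching has been solved on the complete graph [8,9] and in dimension one [10]. For points in the unit square, the optimal cost is asymptotic to a constant times the square root of their number [11], but this constant is known only numerically. The two-dimensional bipartite problem, which is governed by large-scale density fluctuations, is better understood [12]. We know of no published closed form for the non-bipartite constant in any two-dimensional geometry. We shall compute it for the Brownian sphere [13,14].

The decomposition that we use comes from combinatorial optimization. Blossoms are due to Edmonds [15]. The description of a canonical dual solution by the level sets of a potential is due to Sebő [16], and the optimality and disjointness lemmas below are a generic metric version of his theory. Our contribution is to enumerate these structures and to recognize in their generating function the optimal transport map of Brenier [17]. Perturbative solutions of the Monge–Ampère equation for matrix models were constructed by Guionnet and Shlyakhtenko [18]. The reduction to one variable in Sect. 4 is a formal counterpart of a result of Biane and Voiculescu [19].

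### 1.2. Definitions

A *graph* consists of vertices and of half-edges attached to them. Some half-edges are paired into edges, and the others are called *legs*. Loops and multiple edges are allowed. A graph is *closed* if it has no leg. A *marked graph* $(G,T)$ is a graph with a set $T$ of vertices, called *terminals*. Automorphisms act on half-edges and preserve $T$.

Let $G$ be closed and connected, and let $|T|$ be even. A *$T$-join* is a set of edges whose set of odd-degree vertices is $T$. Given edge lengths $\ell_e>0$, we denote by $\tau(G,T)$ the least length of a $T$-join. It equals the least cost of a perfect matching of $T$ for the shortest path distance [6]. Unless stated otherwise, the lengths are independent exponential variables of mean 1.

Let $V_0,V_1$ be formal power series in finitely many *couplings*, without constant term, whose coefficients are polynomials in $x\in\mathbb R^D$ vanishing at $0$. The *amplitude* $w(G,T)$ is defined by the usual Feynman rules. A vertex of degree $d$ carries the tensor $\partial^dV_1(0)$ if it is a terminal and $\partial^dV_0(0)$ otherwise. Indices are contracted along edges, and each leg carries $x$. We set
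$$V_\pm=V_0\pm V_1,\qquad \nu_\pm(dx)=\frac1{Z_\pm}\,e^{-|x|^2/2+V_\pm(x)}\frac{dx}{(2\pi)^{D/2}},$$
where $Z_\pm$ normalizes the total mass to 1 and integrals are computed order by order in the couplings. By Wick's theorem,
$$\log Z_\pm=\sum_{(G,T)\ \text{closed connected}}(\pm1)^{|T|}\frac{w(G,T)}{|\mathrm{Aut}(G,T)|}.\tag{1.1}$$

The *formal Brenier map* is the gradient $\Theta$, with polynomial coefficients and equal to the identity at zero coupling, which sends $\nu_-$ to $\nu_+$. It is unique. Indeed, a lowest order coefficient $\nabla f$ in the difference of two such maps is orthogonal, for the Gaussian measure, to every polynomial gradient, hence to itself. Its existence will be shown in Sect. 3.4. The squared Wasserstein distance is the series
$$W^2(\nu_+,\nu_-)=\int|\Theta(x)-x|^2\,\nu_-(dx).$$

### 1.3. Overview of the main results

**Theorem 1 (transport formula).** *For all $V_0,V_1$ as above,*
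$$\sum_{\substack{(G,T)\ \text{closed connected}\\ |T|\ \text{even}}}\frac{w(G,T)}{|\mathrm{Aut}(G,T)|}\;\mathbb E\,\tau(G,T)=\frac18\,W^2(\nu_+,\nu_-).\tag{1.2}$$

For planar maps, take two polynomials $v_i(x)=\sum_{d\ge1}g_{i,d}\,x^d/d$, $i=0,1$, and set $v_\pm=v_0\pm v_1$. Let $\mathcal E$ be the sum of $\mathbb E\tau/|\mathrm{Aut}|$ over planar maps with an even set of terminals, with a weight $g_{1,d}$ per terminal of degree $d$ and $g_{0,d}$ per other vertex of degree $d$.

Given a polynomial $v$, let $R,S$ be the slice generating functions of [2,5], determined by
$$S=[z^0]\,v'(z+S+R/z),\qquad R=1+[z^{-1}]\,v'(z+S+R/z).\tag{1.3}$$
Let $M$ be the polynomial part at infinity of $(x-v'(x))/\sqrt{(x-S)^2-4R}$. For small real couplings,
$$\rho_v(dx)=\frac1{2\pi}M(x)\sqrt{4R-(x-S)^2}\,dx\tag{1.4}$$
is a probability measure on $[S-2\sqrt R,S+2\sqrt R]$. Its $n$-th moment counts rooted planar maps with an unweighted root vertex of degree $n$ [20].

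**Theorem 2.** *The series $\mathcal E$ converges for small couplings. If $Q_\pm$ denotes the quantile function of $\rho_{v_\pm}$, then*
$$\mathcal E=\frac18\int_0^1\big(Q_+(q)-Q_-(q)\big)^2\,dq.\tag{1.5}$$

For instance, when $v_0$ is even and $v_1$ is odd, the terminals are the vertices of odd degree and $Q_-(q)=-Q_+(1-q)$. Then $\tau$ is the extra length travelled by the Chinese postman, and the total length minus $\tau$ is the maximum cut of the dual map.

We normalize the Brownian sphere as in [13]: it is the limit of uniform triangulations with $n$ faces, with distances multiplied by $(6/n)^{1/4}$. Let $m_k$ be the expected cost of the minimum perfect matching of $2k$ points sampled independently from its volume measure. Define polynomials $P_j$ by
$$P_1=z,\qquad P_{j+1}=3(2j-1)P_j-z(1-z)(3+2z)P_j',\tag{1.6}$$
and set $I_1=-2\pi$ and, for $k\ge2$,
$$I_k=\sum_{j\ \mathrm{odd}}\binom{2k}{j}\int_0^1P_j(z)P_{2k-j}(z)\,z^{-7/2}\sqrt{1-z}\,dz.$$

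**Theorem 3.** *For every $k\geq1$,*
$$m_k=\frac{2^{-5/4}\,6^{3-2k}}{\sqrt\pi\;\Gamma(2k-9/4)}\,I_k.\tag{1.7}$$
*Furthermore,*
$$\lim_{k\to\infty}\frac{m_k}{k^{3/4}}=\beta=\frac{2^{9/4}\,\Gamma(3/10)}{\sqrt{15\pi}\;\Gamma(4/5)}=1.7805\ldots\tag{1.8}$$

For $k=1$ we recover the known mean distance between two points, $m_1=3\cdot2^{1/4}\Gamma(5/4)/\sqrt\pi$ [21]. Since $I_k/\pi$ is rational, so are all the ratios $m_k/m_1$. The first ones are
$$\frac{m_2}{m_1}=\frac{91}{54},\qquad \frac{m_3}{m_1}=\frac{48703}{21384}.$$

### 1.4. Outline of the paper

Sect. 2 checks the formulas on two examples. Sect. 3 introduces the blossom decomposition and proves Theorem 1. Sect. 4 extracts the planar part and proves Theorem 2. Sect. 5 treats cubic maps with leaves and their scaling limit, and proves Theorem 3. Sect. 6 gathers some remarks.

## 2. First simple cases

### 2.1. Cycles

Take $D=1$, $V_0=0$ and $V_1=bx^2/2$. The measures $\nu_\pm$ are centered Gaussians of variances $1/(1\mp b)$, so that
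$$\frac18W^2=\frac14\Big(\frac1{1-b^2}-\frac1{\sqrt{1-b^2}}\Big).$$
The graphs are cycles of $2k$ terminals, with $4k$ automorphisms, and (1.2) gives $\mathbb E\tau=k\big(1-4^{-k}\binom{2k}k\big)$. Such a cycle has two $T$-joins, and this is indeed the mean of the minimum of two independent sums of $k$ exponential variables.

### 2.2. Cubic maps with two vertices

Take $v_0=0$ and $v_1=gx^3/3$. At first order $Q_\pm=x\pm g(x^2+2)/3$, where $x$ is the quantile of the semicircle law. Hence (1.5) gives $\mathcal E=\frac59g^2+\cdots$. There are two planar cubic maps with two vertices. The triple edge has 6 automorphisms and $\mathbb E\tau=1/3$. The dumbbell has 2 automorphisms and $\mathbb E\tau=1$. Their contributions add up to $1/18+1/2=5/9$.

## 3. The blossom decomposition

We first work with an *odd* number of terminals. The even case is recovered in Sect. 3.5.

### 3.1. Blossoms

A *blossom* is a connected marked graph, possibly with legs, together with a recursive construction from disjoint smaller blossoms, its *children*. There are two kinds:

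- A *star* consists of a new vertex $c$, its center, and of $j\ge0$ children. One leg of each child is paired with a half-edge of $c$. The number $j$ is even if $c$ is a terminal and odd otherwise.
- A *ring* consists of an odd number $m\ge1$ of children, joined into an unoriented cycle by $m$ new edges. Each child provides two distinct legs.

By induction, every blossom contains an odd number of terminals. We denote by $\deg B$ the number of legs of $B$.

Let $(G,T)$ be closed and connected, with $|T|$ odd, $n$ vertices and edge set $E$. A *decomposition* $\mathcal B$ of $(G,T)$ is a blossom structure on it. It is determined by the family of all blossoms appearing in the construction, viewed as subgraphs of $G$. There are $n$ stars in this family. There are $b=|E|-n+1$ rings, since each ring adds one to the cycle rank and stars add nothing. Hence there are exactly $|E|$ *proper* blossoms, i.e. blossoms other than $G$, and each has at least one leg.

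### 3.2. The cone of a decomposition

For a proper blossom $B$, let $\chi_B(e)\in\{0,1,2\}$ be the number of half-edges of $e$ which are legs of $B$. The *cone* of $\mathcal B$ is the set of length vectors
$$\ell=\sum_{B\ \mathrm{proper}}y_B\,\chi_B,\qquad y_B>0.\tag{3.1}$$
Introduce *heights* $H_B$, defined up to a common shift by $y_B=H_{\mathrm{parent}(B)}-H_B$. Let $H_u$ be the height of the star centered at the vertex $u$, and $H_e$ that of the blossom in which the edge $e$ is created. A half-edge of $e$ at $u$ is a leg of exactly those blossoms which contain $u$ but not $e$. For an edge with endpoints $u,u'$, we therefore have
$$\ell_e=2H_e-H_u-H_{u'}.\tag{3.2}$$

**Volume lemma.** *The exponential lengths belong to the cone of $\mathcal B$ with probability $2^b\prod_{B\ \mathrm{proper}}1/\deg B$.*

*Proof.* Since $\sum_e\ell_e=\sum_By_B\deg B$, it suffices to show that the square integer matrix $(\chi_B(e))$ has determinant $\pm2^b$. Equivalently, its kernel on the torus $(\mathbb R/\mathbb Z)^{|E|}$ must have $2^b$ elements. We thus solve $\ell=0$ in (3.2), with heights in $\mathbb R/\mathbb Z$.

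We claim that all vertices of a blossom then have the same height, and argue by induction. In a star, the equation of each new edge says that the corresponding child has the vertex height of the center. In a ring of height $H$, whose children have vertex heights $h_1,\dots,h_m$, the equations read $h_i+h_{i+1}=2H$ cyclically. As $m$ is odd, they say that all $h_i$ are equal and that $2H=2h_1$.

This proves the claim, and leaves two choices of height for each ring. Up to a common shift there are $2^b$ solutions, Q.E.D.

**Optimality lemma.** *If $\ell$ is given by (3.1), then for every vertex $u$*
$$\tau(G,T\triangle\{u\})=\sum_{B\not\ni u}y_B.\tag{3.3}$$
*There is an optimal join whose edges at $u$ are exactly the new edges of the star centered at $u$.*

*Proof.* A blossom not containing $u$ contains an odd number of vertices of $T\triangle\{u\}$. Any join must therefore use one of its legs, and has length at least the right-hand side of (3.3).

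Conversely, for a blossom $B$ and a vertex $u\in B$, we construct a $((T\cap B)\triangle\{u\})$-join $J(B,u)$ of $B$. We first select some of the new edges of $B$:

- if $B$ is a star centered at $u$, all of them;
- if $B$ is a star and $u$ lies in a child, all but the one leading to this child;
- if $B$ is a ring, those which match in consecutive pairs the children not containing $u$.

Each child $B_i$ not containing $u$ meets exactly one selected edge, at a vertex $u_i$. For the child containing $u$, if any, we set $u_i=u$. We then add all the joins $J(B_i,u_i)$. The parity rule for stars ensures that the degree of the center has the right parity.

By induction, $J(B,u)$ uses exactly one leg of each sub-blossom not containing $u$, and no leg of those containing $u$. Indeed, the selected edge at $u_i$ provides the missing leg precisely to the sub-blossoms of $B_i$ which contain $u_i$. Hence $J(G,u)$ attains the bound and has the stated edges at $u$, Q.E.D.

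**Disjointness lemma.** *The cones of distinct decompositions are disjoint.*

*Proof.* By (3.3), $\tau(G,T\triangle\{u\})-H_u$ does not depend on $u$. Thus $\ell$ determines the heights of the vertices up to a shift, and then those of the edges by (3.2). The vertices and edges of height at most $h$ form a subgraph, whose connected components are the maximal blossoms of height at most $h$. Every blossom $B$ appears in this way, for $h=H_B$. Hence $\ell$ determines $\mathcal B$, Q.E.D.

It follows that the sum $p(G,T)$ of the probabilities of all cones is at most 1. We shall see shortly that it equals 1.

### 3.3. Recursive equation for the generating function

Give each blossom the weight $w/|\mathrm{Aut}|$, where automorphisms preserve the construction. Multiply it by 2 for each ring in the construction, and by $1/\deg B$ for each blossom $B$ in the construction having legs, including the blossom itself. Let $U(x)$ be the total weight of blossoms with legs, and $C$ that of closed blossoms. By the volume lemma,
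$$C=\sum_{|T|\ \mathrm{odd}}\frac{w(G,T)}{|\mathrm{Aut}(G,T)|}\,p(G,T).\tag{3.4}$$

The operator $x\cdot\nabla$ cancels the last factor $1/\deg B$, while $\nabla U$ and the Hessian $K=\nabla^2U$ count blossoms with one and two distinguished legs. Stars with $j$ children contribute $\partial^jV_i(x)[\nabla U,\dots,\nabla U]/j!$, with $i=1$ for $j$ even and $i=0$ for $j$ odd. Rings with $m$ children contribute $2\,\mathrm{tr}K^m/(2m)$. Setting
$$\varphi=x+\nabla U,\qquad\psi=x-\nabla U$$
and summing over $j$ and over odd $m$, we obtain
$$x\cdot\nabla U+C=\frac12\big(V_+(\varphi)-V_-(\psi)\big)+\frac12\log\frac{\det(1+K)}{\det(1-K)}.\tag{3.5}$$

### 3.4. Solving the recursive equation

Since $4\,x\cdot\nabla U=|\varphi|^2-|\psi|^2$, Eq. (3.5) may be rewritten as
$$e^{-|\varphi|^2/2+V_+(\varphi)}\det D\varphi=e^{2C}\,e^{-|\psi|^2/2+V_-(\psi)}\det D\psi.\tag{3.6}$$
The change of variables formula holds for formal Gaussian integrals. Indeed, for $\varphi_\theta=x+\theta\nabla U$, the $\theta$-derivative of $F(\varphi_\theta)\det D\varphi_\theta$ is a divergence. Integrating (3.6) thus gives $Z_+=e^{2C}Z_-$.

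**Covering lemma.** *For every closed connected $(G,T)$ with $|T|$ odd, the lengths almost surely belong to exactly one cone.*

*Proof.* By (1.1), $C=\frac12\log(Z_+/Z_-)$ equals the sum (3.4) with each $p(G,T)$ replaced by 1. Take $D=1$, with an independent coupling for each type of vertex and each degree up to the maximal degree of $G$. Each coefficient of the difference of the two sums is a finite combination of the numbers $1-p\ge0$, with positive coefficients. All these numbers therefore vanish, Q.E.D.

Let $\mu$ be the formal probability measure with density proportional to (3.6). Then $\varphi$ sends $\mu$ to $\nu_+$ and $\psi$ sends $\mu$ to $\nu_-$. The map $\varphi\circ\psi^{-1}$ sends $\nu_-$ to $\nu_+$. It is a gradient, because its Jacobian matrix $(1+K)(1-K)^{-1}$ is symmetric. Hence it is the Brenier map $\Theta$, and
$$W^2(\nu_+,\nu_-)=\int|\varphi-\psi|^2d\mu=4\int|\nabla U|^2d\mu.\tag{3.7}$$

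### 3.5. Proof of the transport formula

Let now $|T|$ be even, and let $J$ be the almost surely unique minimum $T$-join. Denote by $G_e$ the graph obtained by inserting a bivalent vertex $o$ in the edge $e$. The sum of two exponential variables has density $\ell e^{-\ell}$, so that
$$\mathbb E\,\tau(G,T)=\sum_e\mathbb E\big[\ell_e\mathbf 1_{e\in J}\big]=\sum_e\mathbb P\big(\text{the minimum $T$-join of $G_e$ passes through }o\big).$$
We declare $o$ to be a terminal carrying the identity tensor, which does not change the amplitude, and we decompose $(G_e,T\cup\{o\})$. By the optimality lemma with $u=o$, the minimum $T$-join passes through $o$ exactly when the star centered at $o$ has two children.

By the covering and volume lemmas, the left-hand side of (1.2) is thus the total weight $C'$ of closed blossoms containing exactly one such additional star. To count them, we add the term $\frac\varepsilon2|\nabla U|^2$ to the right-hand side of (3.5) and work modulo $\varepsilon^2$. This perturbs $U$, hence $\varphi$ and $\psi$, and changes $C$ into $C+\varepsilon C'$. The left-hand side of (3.6) acquires a factor $1+\varepsilon|\nabla U|^2$. Integrating as before, we find
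$$Z_+\Big(1+\varepsilon\int|\nabla U|^2d\mu\Big)=e^{2C}(1+2\varepsilon C')\,Z_-.$$
Hence $C'=\frac12\int|\nabla U|^2d\mu$, and Theorem 1 follows from (3.7), Q.E.D.

## 4. Planar maps

### 4.1. Extracting the planar part

We apply Theorem 1 to the space of $N\times N$ Hermitian matrices, with scalar product $N\,\mathrm{tr}XY$ and $V_i(X)=N\,\mathrm{tr}\,v_i(X)$. Amplitudes then expand into sums over maps [20]. The left-hand side of (1.2) becomes the analogue of $\mathcal E$ for maps of all genera $\mathfrak g$, with an extra weight $N^{2-2\mathfrak g}$. In particular $\mathcal E=\lim_{N\to\infty}W^2/(8N^2)$, coefficient by coefficient.

Similarly, a connected map of genus $\mathfrak g$ with legs contributes $N^{2-2\mathfrak g}$ times a product of normalized traces $N^{-1}\mathrm{tr}X^j$, one for each face containing legs. The other factors in the weight of a blossom do not depend on $N$. It follows that the coefficients of $\nabla U$ are polynomials in $X$, in its normalized traces and in $N^{-2}$. Perturbations of the identity of this form are stable under composition and inversion, so $\Theta=\varphi\circ\psi^{-1}$ has the same form.

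Write $\rho_\pm=\rho_{v_\pm}$. Under $\nu_\pm$, the mean of a product of normalized traces tends, coefficient by coefficient, to the product of the corresponding moments of $\rho_\pm$ [20]. Let $\theta(x)$ be obtained from $\Theta$ by replacing $X$ by $x$, the normalized traces by the moments of $\rho_-$, and $N^{-2}$ by 0. Letting $N\to\infty$ gives, for every polynomial $f$,
$$\int f(\theta(x))\,d\rho_-=\int f\,d\rho_+,\qquad \mathcal E=\frac18\int(\theta(x)-x)^2\,d\rho_-.\tag{4.1}$$

### 4.2. Identification with the monotone rearrangement

For small real couplings, let $F_\pm$ be the distribution function of $\rho_\pm$ and set $\theta^*=F_+^{-1}\circ F_-$. The quantities $R,S,M$ are analytic in the couplings, and equal $1,0,1$ at the origin. By (1.4), $F_\pm$ is a local analytic coordinate inside the support. So are $F_\pm^{2/3}$ near the left endpoint and $(1-F_\pm)^{2/3}$ near the right one. Therefore $\theta^*$ extends to a jointly analytic function of $x$ near $[-2,2]$ and of the couplings near 0.

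The Taylor series of $\theta^*$ in the couplings satisfies the first relation in (4.1). A lowest order coefficient of $\theta^*-\theta$ is then an analytic function which is orthogonal to every polynomial $f'$ for the semicircle law. It must vanish, so $\theta$ is the Taylor series of $\theta^*$. The second relation in (4.1) now gives Theorem 2, Q.E.D.

## 5. Matchings on the Brownian sphere

### 5.1. Cubic maps with leaves

We take $v_0=gx^3/3$ and $v_1=hx$, so that the terminals are the leaves and all other vertices are cubic. Let $Z_k(g)$ count such planar maps with $2k$ labelled leaves, with a weight $g$ per cubic vertex. Let $A_k(g)$ be the same sum with an extra factor $\mathbb E\tau$. Then
$$A_k=\partial_h^{2k}\mathcal E\big|_{h=0},\qquad Z_k=\partial_h^{2k-1}\int x\,d\rho_+\Big|_{h=0}.$$

For $v=v_+$ and small $g>0$, Eqs. (1.3) are solved by $R=g^{-2/3}/(2\sigma)$ and $S=1/(2g)-g^{-1/3}\sigma$, where $\sigma=\sigma(t)$ is the largest root of
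$$\sigma^2+\frac1\sigma=t,\qquad t=\frac{g^{-4/3}}4-h\,g^{-1/3}.$$
In the variable $\xi$ defined by $x=1/(2g)+g^{-1/3}\xi$, the measure (1.4) has density
$$\frac{\sigma-\xi}{2\pi}\sqrt{2/\sigma-(\xi+\sigma)^2}.$$
A direct computation shows that the $t$-derivative of this density is $\frac1{2\pi}\partial_\xi\sqrt{2/\sigma-(\xi+\sigma)^2}$. Its quantile function $Y(t,q)$ therefore satisfies
$$\partial_tY=-\frac1{\zeta},\qquad \zeta=\sigma-Y.\tag{5.1}$$
In particular $\int_0^1\partial_tY\,dq=-1/(2\sigma)$. By Theorem 2, at $t=g^{-4/3}/4$,
$$A_k=\frac{g^{-(2k+2)/3}}2\sum_{j\ \mathrm{odd}}\binom{2k}j\int_0^1\partial_t^jY\;\partial_t^{2k-j}Y\,dq,\qquad Z_k=g^{-2k/3}\,\partial_t^{2k-2}\frac1{2\sigma}.\tag{5.2}$$
For $k=1$ this gives $A_1=g^{-4/3}\big(\sigma-\sqrt{\sigma^2-1/(2\sigma)}\big)$, which agrees with the first moment of the two-point function of [4].

The critical values are $\sigma_c=2^{-1/3}$, $t_c=3\cdot2^{-2/3}$ and $g_c^{-2}=12\sqrt3$. For even $n$, the coefficient of $g^n$ in $Z_k$ is asymptotic to a constant times $n^{2k-7/2}g_c^{-n}$ [4, Lemma 1]. It vanishes for odd $n$. Since $\mathbb E\tau$ is at most the number of edges, both series converge for $g<g_c$. By analyticity, (5.2) holds on the whole interval $(0,g_c)$.

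### 5.2. Behaviour at the critical point

Set $\delta=t-t_c$ and $\omega=\sqrt{3\delta}$. Then $\sigma$ is analytic in $\omega$, with $\sigma=\sigma_c+\omega/3+O(\omega^2)$. For $q$ uniform in $(0,1)$, the variable $\zeta$ has density
$$\frac\zeta{2\pi}\sqrt{(\zeta-\zeta_-)(\zeta_+-\zeta)},\qquad\zeta_\pm=2\sigma\pm\sqrt{2/\sigma},$$
where $\zeta_-\sim\omega$ and $\zeta_+\to4\sigma_c$. Dominated convergence gives, for $m\ge3$,
$$\int_0^1\Big(\frac\omega\zeta\Big)^mdq\sim\frac{\sqrt{\sigma_c}}\pi\,\omega^{5/2}\int_0^1z^{m-7/2}\sqrt{1-z}\,dz.\tag{5.3}$$

By (5.1) we have $\partial_t\zeta=\sigma'+1/\zeta$. Hence $\partial_t^jY$ is a polynomial in $1/\zeta$ and in the derivatives of $\sigma$, divisible by $\zeta^{-2}$ when $j\ge2$. It is homogeneous of weight $2j-1$, if $1/\zeta$ has weight 1 and $\sigma^{(i)}$ has weight $2i-1$.

To leading order, we may replace the derivatives of $\sigma$ by those of $\omega/3$ in this polynomial. With $z=\omega/\zeta$, the differentiation rules become
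$$\partial_t\omega=\frac3{2\omega},\qquad\partial_tz=\frac{z(1-z)(3+2z)}{2\omega^2}.$$
By (1.6), $\partial_t^jY$ is then replaced by $(-1)^j2^{1-j}\omega^{1-2j}P_j(z)$.

The recursion (1.6) sends $z^m$ to $3(2j-1-m)z^m+mz^{m+1}+2mz^{m+2}$. Thus $P_j$ has degree $2j-1$ and nonnegative coefficients, and is divisible by $z^2$ for $j\ge2$. For $k\ge2$, all products in (5.2) are divisible by $\zeta^{-3}$, so (5.3) applies and yields
$$A_k\sim g_c^{-(2k+2)/3}\,\frac{\sqrt{\sigma_c}}\pi\,2^{1-2k}I_k\,(3\delta)^{9/4-2k}.$$
On the other hand,
$$Z_k\sim g_c^{-2k/3}\,\frac{\sqrt3\;\Gamma(2k-5/2)}{12\sqrt\pi\,\sigma_c^2}\,\delta^{5/2-2k}.$$
Using $g_c^{-2/3}=2^{2/3}\sqrt3$ and $\delta\sim2^{4/3}(1-g/g_c)$, we arrive at
$$\frac{A_k}{Z_k}\sim\frac{2^{-5/4}\,6^{3-2k}\,I_k}{\sqrt\pi\;\Gamma(2k-5/2)}\Big(\frac{24}{1-g/g_c}\Big)^{1/4}.\tag{5.4}$$

### 5.3. Passing to the Brownian sphere

We use three known results.

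- **(a)** A uniform rooted triangulation with $n$ faces, with loops and multiple edges allowed, converges to the Brownian sphere when distances are multiplied by $(6/n)^{1/4}$ [13]. The convergence holds in the Gromov–Hausdorff–Prokhorov sense for the uniform measure on vertices [22].
- **(b)** Give exponential lengths to the edges of the dual cubic map. Uniformly over pairs of faces, their distance equals $2\sqrt3$ times the graph distance between incident vertices, up to an error $o(n^{1/4})$ in probability [23].
- **(c)** For cubic maps with two leaves, counted with a weight $\gamma$ per face, the density of the distance $\ell$ between the leaves has generating function $\partial_\ell^3\log(\Sigma\cosh\Sigma\ell+\alpha\sinh\Sigma\ell)$. Here $\alpha^3-\alpha/4+\gamma=0$ and $\Sigma^2=3\alpha^2/2-1/8$, with $\alpha=\Sigma=1/2$ at $\gamma=0$ [4].

We also need to compare uniform faces with uniform vertices.

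**Allocation lemma.** *In a planar triangulation, one can assign to each face a vertex at distance at most 1 from it, in such a way that no vertex is used more than twice.*

*Proof.* Let $\mathcal F$ be a set of faces, $A$ the set of their vertices, and $A^+$ the set of vertices at distance at most 1 from $A$. By Hall's theorem, it suffices to show that $|\mathcal F|\le2|A^+|$.

Consider a component of the submap induced on $A$, with $a$ vertices. Its faces satisfy $\sum(\deg-2)=2a-4$. Hence it carries at most $2a$ faces of $\mathcal F$, plus one for each of its bounded faces of degree 1. Such a face contains a neighbour of the vertex of its loop, and this neighbour is not in $A$. These neighbours are all distinct: bounded faces of degree 1 are disjoint or nested, and no edge crosses a loop. Summing over the components proves the bound, Q.E.D.

A triangulation with $V$ vertices has $2V-4$ faces. The vertex assigned to a uniform face is therefore uniform up to a total variation error $O(1/V)$.

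**Scaling lemma.** *For a random planar map with $n$ cubic vertices and $2k$ labelled leaves, chosen with weight $1/|\mathrm{Aut}|$, we have $\mathbb E\tau\sim m_k(24n)^{1/4}$ as $n\to\infty$ through even values.*

*Proof.* The map may be sampled from a uniform rooted cubic map by inserting the leaves one at a time, each on the left of a uniform oriented edge. At each insertion, the first part of the subdivided edge keeps its length, and the two other new edges receive fresh exponential lengths. Distances between old vertices change by at most the sum of the $4k$ fresh lengths.

With probability $1-o(1)$ the chosen edges are distinct original edges. Their endpoints can be coupled with independent uniform vertices, that is, with uniform faces of the dual triangulation. Since $2\sqrt3\,(n/6)^{1/4}=(24n)^{1/4}$, it follows from (a), (b) and the allocation lemma that $\tau/(24n)^{1/4}$ converges in law to the optimal cost on the Brownian sphere.

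It remains to check uniform integrability. As $\tau$ is at most a sum of $k$ distances between leaves, the same coupling reduces the question to $k=1$. By (c), the generating function of the second moment of the distance is $2\log\frac{\alpha+\Sigma}{2\Sigma}$.

Set $\gamma_c=g_c^2$. The branch $\alpha$ is analytic outside $[\gamma_c,\infty)$, where it is a simple root, so that $\Sigma\ne0$ there. Also $\alpha+\Sigma\ne0$, since $\alpha^2=\Sigma^2$ forces $\gamma=0$. The derivative of the generating function is thus analytic in this slit plane, and it is $O(|\gamma-\gamma_c|^{-1})$ near $\gamma_c$. By the transfer theorem [24], the coefficient of $\gamma^F$ in the generating function is $O(F^{-1}\gamma_c^{-F})$. The number of maps is of order $F^{-3/2}\gamma_c^{-F}$, so the second moment is $O(F^{1/2})=O(n^{1/2})$, Q.E.D.

For $k\ge2$, summing the scaling lemma against the coefficients of $Z_k$ gives
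$$\frac{A_k}{Z_k}\sim m_k\,\frac{\Gamma(2k-9/4)}{\Gamma(2k-5/2)}\Big(\frac{24}{1-g/g_c}\Big)^{1/4}.$$
Comparison with (5.4) proves (1.7). For $k=1$, the singular part of $A_1$ is asymptotic to $-g_c^{-4/3}\sqrt{\sigma_c\omega}$, which is the expression of Sect. 5.2 with $I_1=-2\pi$. The same comparison then applies to the $g$-derivatives of $A_1$ and $Z_1$.

### 5.4. A large number of points

We first resum the polynomials $P_j$. For $s\ge0$ and $q>0$, define $y(s,q)$ and $z(s,q)$ by
$$q=2p^5+5\sqrt s\,p^3\quad(p>0),\qquad y=\sqrt s+p^2,\qquad z=\frac{3\sqrt s}{2y+\sqrt s}.$$
At fixed $q$ we have $\partial_sy=z/(2\sqrt s)$ and $\partial_sz=z(1-z)(3+2z)/(6s)$, hence
$$\partial_s^jy=3(-1)^{j-1}6^{-j}s^{1/2-j}P_j(z).\tag{5.5}$$
Thus $\partial_sy$ is completely monotone, and by Bernstein's theorem [25] the Taylor series of $y$ at $s=1$ represents it on $(0,2)$. With $z_1=z(1,q)$ and $0\le h<1$, we get
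$$\Delta:=y(1+h,q)-y(1-h,q)=6\sum_{j\ \mathrm{odd}}\frac{(h/6)^j}{j!}P_j(z_1).$$
Moreover $|dq|=5(3/2)^{5/2}z_1^{-7/2}\sqrt{1-z_1}\,|dz_1|$. All terms being nonnegative, (1.7) yields
$$\Psi(h):=\int_0^\infty\big(\partial_h^2(\Delta^2)-2z_1^2\big)dq=\kappa\sum_{k\ge2}m_k\frac{\Gamma(2k-9/4)}{(2k-2)!}\,h^{2k-2},\tag{5.6}$$
where $\kappa=\frac56(3/2)^{5/2}2^{5/4}\sqrt\pi$.

We now let $h\to1$. Put $q=2u^5$, so that $y(s,q)\ge y(0,q)=u^2$ and $dq=10u^4du$. By (5.5),
$$\partial_sy=\frac3{2(2y+\sqrt s)}\le\frac3{4u^2},\qquad-\sqrt s\,\partial_s^2y=\frac{3(1+2z)}{4(2y+\sqrt s)^2}\le\frac9{16u^4}.$$
For $s\le2$ and large $u$, this gives $y=u^2+O(u^{-2})$ and $\partial_sy=3/(4u^2)+O(u^{-4})$. Consequently, uniformly in $h$,
$$\Delta=O(\min(1,u^{-2})),\qquad(\partial_h\Delta)^2-z_1^2=O(\min(u^{-4},u^{-6})).$$
All contributions to $\Psi$ thus remain bounded, except that of $-2\Delta\,\partial_s^2y(1-h,q)$. Since $-\sqrt s\,\partial_s^2y\to3/(16u^4)$ as $s\to0$, dominated convergence and scaling give
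$$\sqrt{1-h}\;\Psi(h)\longrightarrow\frac{15}4\int_0^\infty\big(y(2,2u^5)-u^2\big)du=\frac{15}4\,2^{3/4}L,\tag{5.7}$$
where $L=\int_0^\infty(1+p^2-u^2)\,du$ with $u^5=p^5+\frac52p^3$.

Integrating by parts,
$$L=\lim_{p\to\infty}\Big((1+p^2)u-\frac{u^3}3-\int_0^{p^2}r^{3/10}\big(r+\tfrac52\big)^{1/5}dr\Big).$$
At infinity, the first two terms expand in odd powers of $p$. Hence $-L$ is the constant term in the expansion of the integral, which is the analytic continuation of Euler's beta integral:
$$L=-\Big(\frac52\Big)^{3/2}\frac{\Gamma(13/10)\,\Gamma(-3/2)}{\Gamma(-1/5)}=\Big(\frac52\Big)^{3/2}\frac{2\sqrt\pi\;\Gamma(3/10)}{25\,\Gamma(4/5)}.$$
Karamata's Tauberian theorem [25], applied to (5.6) and (5.7), now gives
$$\sum_{i\le k}m_i\,i^{-5/4}\sim2\beta\sqrt k,\qquad\beta=\frac{15\sqrt2\,L}{\kappa\sqrt\pi},\tag{5.8}$$
and this value of $\beta$ is the one in (1.8).

It remains to remove the averaging. Consider two even sets of points and their union. By the triangle inequality, each of the three optimal costs is at most the sum of the other two. Hence $|m_{k+j}-m_k|\le m_j$.

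Averaging the inequality $m_k\le m_i+m_{k-i}$ over $i$ and using (5.8), we find $m_k=O(k^{3/4})$. Therefore $|m_i-m_k|=O((\varepsilon k)^{3/4})$ for $k\le i\le(1+\varepsilon)k$. Restricting the sum (5.8) to this range shows that $m_kk^{-3/4}=\beta+O(\varepsilon^{3/4})+o(1)$. Letting $\varepsilon\to0$ completes the proof of Theorem 3, Q.E.D.

## 6. Discussion

Planarity plays no role in Sect. 3. The transport formula applies equally to random graphs with given degrees ($D=1$), to maps of higher genus, and to maps carrying a spin system (several matrices). What is special to Theorem 2 is that the transport problem becomes one-dimensional, hence explicit. For several matrices we do not know the Brenier map in closed form.

The exponential law, on the other hand, is essential. It makes the variables $y_B$ independent within each cone, and it excludes ties. For unit lengths, many edges may be created at the same height, and stars and rings no longer suffice.

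Finally, our results concern expectations. We expect that the optimal cost on the Brownian sphere, divided by $k^{3/4}$, converges to $\beta$ in probability, but we have not proved it.
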